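\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\CA}{\mathcal A}
\newcommand{\CI}{\mathcal I}
\newcommand{\cE}{c_{\mathrm{EHZ}}}

\begin{document}

\title[Displacement of convex bodies]{Displacement of convex bodies and closed characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Floer theory bounds displacement energy from below. We prove that for convex bodies in $\R^{2n}$ this bound is sharp in every dimension: the displacement energy and the cylindrical capacity both equal the least action of a closed characteristic on the boundary. Likewise, the energy needed to move a convex body off a Lagrangian plane is the least action of a characteristic chord. As an application we compute the displacement energy, inside a narrow cylinder, of the product of a polydisk with an arbitrary convex body.
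\end{abstract}

\keywords{Displacement energy, cylindrical capacity, convex bodies, closed characteristics, polydisks}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Fukaya, Oh, Ohta and Ono \cite{fooo:book,fooo:poly} proved that the displacement energy of a Lagrangian submanifold is at least the torsion threshold of its Floer cohomology. They used this to estimate the energy needed to displace a polydisk inside a cylinder, a problem studied by Hind \cite{hind}. Floer theory gives lower bounds of the same kind for general compact sets; see \cite[Section 10]{dg} for a recent account. Such arguments produce no displacing isotopy, and so they leave open whether the bound is the true value.

The basic test case is a convex body $K\subset\R^{2n}$. Let $\cE(K)$ be the least action of a closed characteristic on $\partial K$, the Ekeland--Hofer--Zehnder capacity. By \cite{ak,irie} it is the action level at which the unit of the symplectic cohomology of $K$ dies, so it plays the role of the torsion threshold. Let $e(K)$ be the displacement energy of $K$. Let $c_Z(K)$ be its cylindrical capacity, the infimum of those $a$ for which $K$ embeds symplectically into $D^2(a)\times\C^{n-1}$. The inequalities
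\begin{equation}\label{eq:classical}
\cE(K)\le e(K)\le c_Z(K)
\end{equation}
are due to Hofer and Zehnder \cite{hofer,hz}. The main purpose of this article is to show that they are equalities.

\begin{thm}\label{thm:main}
For every $n\ge1$ and every convex body $K\subset\R^{2n}$ we have
$$
\cE(K)=e(K)=c_Z(K).
$$
\end{thm}

\begin{rem}
It was long conjectured that all normalized symplectic capacities agree on convex bodies; see \cite{viterbo,ostrover,ghr}. The smallest of them is the Gromov width $c_B$ and the largest is $c_Z$, so the conjecture has two halves, $c_B=\cE$ and $\cE=c_Z$. Haim-Kislev and Ostrover \cite{hko} disproved the first half. Theorem \ref{thm:main} proves the second.

The closest earlier result is the case $n=2$, due to Abbondandolo, Edtmair and Kang \cite{aek} and based on work of Edtmair \cite{edtmair}. That proof uses disk-like global surfaces of section of Reeb flows on $S^3$, a tool particular to that dimension. For $n\ge3$ the equality was known, as far as we are aware, only for special bodies, such as those invariant under the Hopf circle action (see \cite{ghr}) and those $C^2$-close to a ball \cite{abe}. Gluskin and Ostrover \cite{go} proved it up to a universal factor for centrally symmetric bodies, using linear maps. Without symmetry, linear maps can miss the true value by a factor of order $\log n$; see Proposition \ref{prop:linear}.
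\end{rem}

By Theorem \ref{thm:main}, the known results on $\cE$ become results on displacement and on embeddings. For instance, the formula of Haim-Kislev \cite{hk} computes $e$ and $c_Z$ for every convex polytope. Items (2) and (3) below follow in the same way from the theorems of Artstein-Avidan and Ostrover on $\cE$ in \cite{ao1} and \cite{ao2} respectively.

\begin{cor}
\begin{enumerate}
\item On convex bodies, $\cE$ is the largest normalized symplectic capacity.
\item For convex bodies $K,K'\subset\R^{2n}$ we have
$\sqrt{e(K+K')}\ge\sqrt{e(K)}+\sqrt{e(K')}$.
\item Let $\Omega\subset\R^n$ be a smooth strictly convex body and $B^n$ the unit ball. The displacement energy of $\Omega\times B^n\subset T^*\R^n$ is the length of the shortest closed billiard trajectory in $\Omega$.
\end{enumerate}
\end{cor}

Our construction also applies to a Lagrangian intersection problem. For an affine Lagrangian subspace $L\subset\R^{2n}$, let $e(K,L)$ be the infimum of the Hofer norms of Hamiltonian diffeomorphisms $\psi$ with $\psi(K)\cap L=\emptyset$. Let $c(K,L)$ be the least action of a characteristic chord of $\partial K$ with both ends on $L$. By Jin and Lu \cite{jl}, the latter is the relative capacity of Lisi and Rieser \cite{lr}.

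\begin{thm}\label{thm:lag}
Let $K$ be a smooth strongly convex body and suppose that $L$ meets its interior. Then we have
$$
e(K,L)=c(K,L).
$$
\end{thm}

A further purpose is to solve the displacement problem of \cite{hind,fooo:poly} when the large factor is an arbitrary convex body.

\begin{thm}\label{thm:cyl}
Let $k,l\ge1$ and $0<\e<1$, and put $Z=D^2(1+\e)^l\times\C^k$. For every convex body $K\subset\C^k$ we have
$$
e^{Z}\bigl(D^2(1)^l\times K\bigr)=\cE(K).
$$
\end{thm}

For $S>1$, the lower bound $S$ is proved in \cite{fooo:poly} when $K$ is the polydisk $D^2(S)^k$ and $l=1$, and when $K$ is the ball of capacity $kS$. In the second case Theorem \ref{thm:cyl} shows that the exact value is $kS$.

We describe the proof of Theorem \ref{thm:main}. Let $\gamma$ be a closed characteristic of least action. Joining one point of $\gamma$ to many others gives a fan of triangles. Each segment of the fan is the characteristic direction of a hyperplane, and these hyperplanes cut $K$ into pieces. Each piece lies in a linear cylinder over a triangle, and the areas of these cylinders add up to about $\cE(K)$.

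The difficulty is to assemble the cylinders into a single one, because the hyperplanes cross inside $K$. We push the hyperplanes into place one after another, which sweeps $K$ by convex hypersurfaces. Minimality of $\gamma$ forces every triangle inscribed in $\gamma$ to have positive symplectic area. As a result, a characteristic of one of the hypersurfaces never returns to the moving face once it has left it. Flow-box coordinates for the sweep then give the embedding.

Two of the ingredients have precedents. Rearranging the velocity of a loop in Clarke's dual principle \cite{clarke}, and relating hyperplane cuts of $K$ to chords of a loop, are ideas of Haim-Kislev \cite{hk}; see also \cite{hko}. The sweep and its area estimate are, to our knowledge, new. The lower bounds in Theorems \ref{thm:lag} and \ref{thm:cyl} come from standard arguments with spectral invariants.

A reader interested only in Theorem \ref{thm:main} needs Sections \ref{sec:notation}--\ref{sec:area} and Subsection \ref{subsec:upper}, which use no Floer theory.

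\section{Notations}\label{sec:notation}

We identify $\R^{2n}$ with $\C^n$, write $J$ for multiplication by $\sqrt{-1}$, and put $\omega(v,v')=\langle Jv,v'\rangle$. The open disk of area $a$ is $D^2(a)$. Our conventions are
$$
X_f=J\nabla f,\qquad \iota_{X_f}\omega=-df,\qquad \{f,g\}=X_f(g)=\omega(\nabla f,\nabla g).
$$
The bracket of two affine functions is a constant, and
\begin{equation}\label{eq:bracket}
\{\omega(\cdot,v),\omega(\cdot,v')\}=\omega(v,v').
\end{equation}

The Hofer norm of a compactly supported Hamiltonian $F$ is $\|F\|=\int_0^1(\max F_t-\min F_t)\,dt$. The norm $\|\psi\|$ of a Hamiltonian diffeomorphism is the infimum of $\|F\|$ over all $F$ generating it. For $Y\subset X$ we put
$$
e^X(Y)=\inf\{\|\psi\|\mid \psi\in \mathrm{Ham}_c(X),\ \psi(Y)\cap\overline Y=\emptyset\},
$$
and we omit $X$ when $X=\R^{2n}$. An embedding of a compact set means an embedding of a neighborhood of it.

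A \emph{convex body} is a compact convex set with nonempty interior. It is \emph{smooth strongly convex} if its boundary is smooth with positive definite second fundamental form. For such a body we place the origin in its interior, and on $L$ if a Lagrangian subspace $L$ is given. Let $H$ be the positively $2$-homogeneous function with $K=\{H\le1\}$. Its Legendre transform is $H^*=h_K^2/4$, where $h_K(v)=\max_{x\in K}\langle x,v\rangle$. The maps $\nabla H$ and $\nabla H^*$ are inverse to each other, and $H^*\circ\nabla H=H$.

\begin{defn}
We treat two cases together. In the \emph{closed case} a $W^{1,2}$ path is \emph{admissible} if its ends coincide. In the \emph{chord case} it is \emph{admissible} if both ends lie on $L$. For an admissible path $z$ we put
$$
\CA(z)=\frac12\int\omega(z,\dot z),\qquad \CI(z)=\int H^*(-J\dot z).
$$
An \emph{admissible characteristic} is an admissible solution $\gamma:[0,T]\to\partial K$ of $\dot\gamma=J\nabla H(\gamma)$ with $T>0$.
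\end{defn}

Along a characteristic, Euler's identity and the convexity of $K$ give
\begin{equation}\label{eq:support}
\omega(x,\dot\gamma)=\langle x,\nabla H(\gamma)\rangle\le\omega(\gamma,\dot\gamma)=2\qquad\text{for all }x\in K.
\end{equation}
In particular $\CA(\gamma)=T$. The least action of an admissible characteristic is $\cE(K)$ in the closed case and $c(K,L)$ in the chord case.

By \cite{hz}, $\cE(K)$ is the Hofer--Zehnder capacity of $K$, and we take this as its definition for an arbitrary convex body. The functions $\cE$, $e$ and $c_Z$ are monotone under inclusion and $2$-homogeneous under dilation, so they are continuous on convex bodies. It therefore suffices to prove Theorem \ref{thm:main} for smooth strongly convex bodies.

\section{Triangles inscribed in a minimal characteristic}\label{sec:triangles}

In this section $K$ is smooth strongly convex. We begin with Clarke's dual principle \cite{clarke,hz,jl}. We include the proof because we need the case of equality.

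\begin{lem}\label{lem:clarke}
In either case there is an admissible characteristic of least action $c>0$. Every admissible path $z:[0,c]\to\R^{2n}$ satisfies $\CA(z)\le\CI(z)$. If equality holds, then $\nabla H^*(-J\dot z)$ agrees almost everywhere with an admissible path.
\end{lem}

\begin{proof}
Consider first admissible paths on $[0,1]$. Subtracting $z(0)$ from $z$ changes neither $\CA$ nor $\CI$. On paths with $z(0)=0$, the functional $\CA$ is weakly continuous in $W^{1,2}$, and $\CI$ is coercive and weakly lower semicontinuous. Hence $\CI$ attains a minimum $c>0$ on $\{\CA=1\}$. By homogeneity, $\CI-c\CA\ge0$ on all admissible paths.

Suppose $\CI(z)=c\CA(z)$ and put $x=\nabla H^*(-J\dot z)$. The first variation gives
$$
\int_0^1\omega(x-cz,\dot\zeta)=0
$$
for all admissible $\zeta$. So $x-cz$ is a constant, which in the chord case lies in $L^\omega=L$. Thus $x$ is admissible and $\dot x=cJ\nabla H(x)$. If $z$ is not constant, then a dilation and a change of time turn $x$ into an admissible characteristic of action $c$.

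Conversely, an admissible characteristic of action $T$, reparametrized linearly by $[0,1]$, has $\CI=T^2$ and $\CA=T$. So $T\ge c$. Finally, passing from $[0,1]$ to $[0,c]$ divides $\CI$ and $x$ by $c$ and preserves $\CA$.
\end{proof}

We fix an admissible characteristic $\gamma:[0,c]\to\partial K$ of least action and put
$$
v(s)=\gamma(c)-\gamma(s).
$$

\begin{lem}\label{lem:positive}
Let $0\le s<s'<c$, and assume $s>0$ in the closed case. Then
$$
\omega(v(s),v(s'))>0.
$$
\end{lem}

\begin{proof}
Let $z:[0,c]\to\R^{2n}$ start at $\gamma(0)$, and let its velocity run through the restrictions of $\dot\gamma$ to $[0,s]$, $[s',c]$ and $[s,s']$, in this order. Then $z$ ends at $\gamma(c)$, so it is admissible. Also $\CI(z)=\CI(\gamma)=c$.

The action of an admissible path is
$$
\CA(z)=\frac12\iint_{\tau<\tau'}\omega(\dot z(\tau),\dot z(\tau'))\,d\tau\,d\tau'.
$$
Exchanging two consecutive arcs reverses the sign of their mutual contribution and affects nothing else. Hence
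$$
\CA(z)=c-\omega\bigl(\gamma(s')-\gamma(s),\,\gamma(c)-\gamma(s')\bigr)=c-\omega(v(s),v(s')).
$$
Lemma \ref{lem:clarke} now gives $\omega(v(s),v(s'))\ge0$.

Suppose equality holds. The path $\nabla H^*(-J\dot z)$ runs through the three arcs of $\gamma$ itself in the new order, so it ends at $\gamma(s')$. By Lemma \ref{lem:clarke} it is admissible. In the chord case this gives $\gamma(s')\in L$. In the closed case the path starts at $\gamma(0)$, because $s>0$, and so $\gamma(s')=\gamma(0)$. In both cases $\gamma|_{[0,s']}$ is an admissible characteristic of action $s'<c$, a contradiction.
\end{proof}

The next definition records all that we use about $\gamma$.

\begin{defn}\label{def:fan}
A \emph{positive fan} for a nonempty compact set $K\subset\R^{2n}$ consists of affine functions $y_0,\dots,y_m$, where $m\ge1$, and positive numbers $d_1,\dots,d_m$ such that
\begin{enumerate}
\item[(a)] $\{y_j,y_k\}>0$ for all $j<k$;
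\item[(b)] $y_{k-1}\le y_k+d_k$ on $K$ for $k=1,\dots,m$;
\item[(c)] $y_m\le0$ on $K$.
\end{enumerate}
We put $a_k=\{y_{k-1},y_k\}$ and call $\sum_{k=1}^m d_k^2/(2a_k)$ the \emph{area} of the fan.
\end{defn}

The set $\{y_{k-1}\ge0,\ y_k\le0,\ y_{k-1}\le y_k+d_k\}$ is a linear symplectic cylinder over a triangle of area $d_k^2/(2a_k)$. These $m$ cylinders cover $K\cap\{y_0\ge0\}$.

\begin{prop}\label{prop:fan}
For every $a>c$ the body $K$ has a positive fan of area less than $a$ such that $y_0\ge0$ on $K$ in the closed case, and $y_0=0$ on $L$ in the chord case.
\end{prop}

\begin{proof}
Choose $s_0<s_1<\dots<s_m<c$, with $s_0>0$ in the closed case and $s_0=0$ in the chord case. Put
$$
\mu_k(x)=\int_{s_k}^c\Bigl(1-\frac12\omega(x,\dot\gamma(s))\Bigr)ds=c-s_k-\frac12\omega(x,v(s_k)).
$$
By \eqref{eq:support} we have $\mu_0\ge\mu_1\ge\dots\ge\mu_m\ge0$ on $K$. By \eqref{eq:bracket} and Lemma \ref{lem:positive},
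$$
\{\mu_j,\mu_k\}=\tfrac14\,\omega(v(s_j),v(s_k))>0\qquad(j<k).
$$
Put $a_k=\{\mu_{k-1},\mu_k\}$, $\alpha=\sum_k a_k$, $d_k=ca_k/\alpha$ and
$$
y_k=d_{k+1}+\dots+d_m-\mu_k .
$$
This is a positive fan of area $c^2/(2\alpha)$, and $y_0=c-\mu_0$.

In the closed case $y_0(x)=\int_0^{s_0}(1-\frac12\omega(x,\dot\gamma))\,ds$, which is nonnegative on $K$. In the chord case $y_0=\frac12\omega(\cdot,v(0))$, which vanishes on $L$ because $v(0)\in L$.

Finally, as the mesh of the resulting partition of $[0,c]$ tends to zero,
$$
\alpha\longrightarrow\frac14\int_0^c\omega(v,\dot v)\,ds=\frac12\CA(\gamma-\gamma(c))=\frac c2 .
$$
So the area of the fan tends to $c$.
\end{proof}

\section{Sweeping by convex hypersurfaces and a coordinate change}\label{sec:sweep}

In this section and the next we prove the following statement. Convexity of $K$ plays no further role in it.

\begin{prop}\label{prop:chart}
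Suppose that a compact set $K\subset\R^{2n}$ has a positive fan $y_0,\dots,y_m$ of area less than $a$. Then there are an open set $U\supset K$ and a diffeomorphism
$$
(P,Q,\Xi):U\longrightarrow\R\times\R\times\R^{2n-2},\qquad \omega=dP\wedge dQ+\Xi^*\omega,
$$
such that
\begin{enumerate}
\item $0<P<1$ and $Q<a$ on $K$;
\item $y_0<0$ on $\{Q\le0\}$.
\end{enumerate}
\end{prop}

Let $t$ be the linear part of $y_m-y_0$. By Definition \ref{def:fan} (a),
$$
b_k:=\{y_k,t\}=\{y_k,y_m\}+\{y_0,y_k\}>0\qquad(0\le k\le m).
$$
Extend $t$ to linear coordinates $(q,t,\xi)\in\R\times\R\times\R^{2n-2}$ with $\omega=dq\wedge dt+\xi^*\omega$. Then $\{f,t\}=\partial f/\partial q$, so that
$$
u_k:=y_k/b_k=q-g_k(t,\xi)
$$
for some affine functions $g_k$.

We fix some constants. Choose $T>\max_Kt$ and put $\tau_*=T-\min_Kt$. Let $R$ be the compact set of points within distance $\tau_*\max_k|X_{u_k}|$ of $K$. Choose
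\begin{equation}\label{eq:M}
M>2+\max_k\max_R|u_k|.
\end{equation}
Let $\chi:\R\to[0,1]$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

The remaining objects depend on a smoothing parameter $\eta\in(0,1]$. Put
$$
\theta(\sigma)=\frac1{1+e^{-\sigma/\eta}},\qquad
\lambda_0(\sigma)=\theta(\sigma),\qquad
\lambda_k(\sigma)=\chi(\sigma)\,\theta(\sigma-kM)\quad(1\le k\le m).
$$
For $\sigma\in\R$ consider the hypersurface
$$
\Sigma_\sigma=\Bigl\{\sum_{k=0}^m\lambda_k(\sigma)e^{-u_k/\eta}=1\Bigr\}.
$$
It is the graph
$$
q=h(\sigma,t,\xi):=\eta\log\sum_{k=0}^m\lambda_k(\sigma)e^{g_k(t,\xi)/\eta}.
$$

\begin{rem}
Let $\sigma=kM-r$ with $1\le k\le m$ and $0<r<M$. For small $\eta$, the part of $\Sigma_\sigma$ in $R$ is a smoothing of the boundary of the polyhedron
$$
\{u_0\ge0,\ \dots,\ u_{k-1}\ge0,\ u_k\ge-r\}.
$$
As $\sigma$ increases through this range, only the face $u_k=-r$ moves.
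\end{rem}

We have $\partial h/\partial\sigma>0$. As $\sigma$ runs over $\R$, the function $h$ increases from $-\infty$ to $h_\infty=\eta\log\sum_ke^{g_k/\eta}$. So the $\Sigma_\sigma$ are the level sets of a smooth function
$$
G:U=\{q<h_\infty(t,\xi)\}\longrightarrow\R .
$$
Since $h_\infty>g_m$, Definition \ref{def:fan} (c) gives $K\subset U$. For $\sigma\le0$ we have $h=g_0+\eta\log\theta(\sigma)<g_0$. Therefore
\begin{equation}\label{eq:halfspace}
y_0<0\quad\text{on }\{G\le0\}.
\end{equation}

Define functions $p_k$ and $w$ on $U$ by setting, on $\Sigma_\sigma$,
$$
p_k=\lambda_k(\sigma)e^{-u_k/\eta},\qquad w=\frac{\partial h}{\partial\sigma}.
$$
Then $p_k\ge0$ and $\sum_kp_k=1$. From $\eta\theta'=\theta(1-\theta)$ we obtain, on $\Sigma_\sigma$,
\begin{equation}\label{eq:w}
w=\sum_{k=0}^mp_k\bigl(1-\theta(\sigma-kM)\bigr)+\eta\chi'(\sigma)\sum_{k=1}^m\theta(\sigma-kM)e^{-u_k/\eta}.
\end{equation}
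In particular
\begin{equation}\label{eq:wlower}
w\ge1-\theta(\sigma)>0\quad\text{on }\Sigma_\sigma .
\end{equation}

Differentiating $q=h(G,t,\xi)$ gives $w\,dG=\sum_kp_k\,du_k$. Thus
\begin{equation}\label{eq:V}
V:=wX_G=\sum_{k=0}^mp_kX_{u_k}.
\end{equation}
This vector field satisfies $V(t)=1$ and $|V|\le\max_k|X_{u_k}|$. It is tangent to the hypersurfaces $\Sigma_\sigma$, which are closed subsets of $\R^{2n}$. So its flow $\phi^\tau$ is complete, and every trajectory meets $\{t=T\}$ exactly once. For $x\in U$ put
$$
\Xi(x)=\xi\bigl(\phi^{T-t(x)}(x)\bigr),\qquad S(x)=\int_0^{T-t(x)}w(\phi^\tau(x))\,d\tau .
$$

\begin{lem}\label{lem:flowbox}
The map $(S,G,\Xi):U\to\R\times\R\times\R^{2n-2}$ is a diffeomorphism, and $\omega=dS\wedge dG+\Xi^*\omega$.
\end{lem}

\begin{proof}
The functions $G$ and $\Xi$ are constant along $V$. Also $V(S)=-w$, that is, $X_G(S)=-1$. Hence the closed form $\beta=\omega-dS\wedge dG-\Xi^*\omega$ satisfies $\iota_V\beta=0$, and so it is invariant under $\phi^\tau$. On $U\cap\{t=T\}$ we have $S=0$ and $\Xi=\xi$, so $\beta$ restricts to zero there. This hypersurface is transverse to $V$ and meets every trajectory. Thus $\beta=0$, and in particular the map is a local diffeomorphism.

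Each value $(\sigma,\xi)$ of $(G,\Xi)$ is taken on exactly one trajectory, the one through $(h(\sigma,T,\xi),T,\xi)$. By \eqref{eq:wlower}, $S$ maps this trajectory bijectively onto $\R$.
\end{proof}

\section{The area estimate}\label{sec:area}

We now bound the projection of $K$ to the $(S,G)$-plane. For $x\in K$, the point $\phi^\tau(x)$ lies in $R$ for $0\le\tau\le\tau_*$, and
\begin{equation}\label{eq:Sbound}
0<S(x)\le\int_0^{\tau_*}w(\phi^\tau(x))\,d\tau .
\end{equation}
Let $f_\eta(\sigma)$ be the maximum of $S$ on $K\cap\Sigma_\sigma$, and put $f_\eta(\sigma)=0$ if this set is empty. The function $f_\eta$ is bounded and upper semicontinuous, and it has compact support.

The faces which have not yet arrived are negligible. Indeed $\theta(\sigma)\le e^{\sigma/\eta}$, so \eqref{eq:M} gives
\begin{equation}\label{eq:negligible}
\theta(\sigma-jM)e^{-u_j/\eta}\le e^{-1/\eta}\quad\text{on }R,\qquad\text{whenever }\sigma\le(j-1)M+1 .
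\end{equation}
In particular, on $R$ the last term of \eqref{eq:w} is at most $Ce^{-1/\eta}$, where $C=m\max\chi'$. This term vanishes unless $0\le\sigma\le1$.

The following lemma is the main step. We write $s_+=\max(s,0)$.

\begin{lem}\label{lem:key}
Let $\sigma=kM-r$, where $1\le k\le m$ and $0<r<M$. Then
$$
\limsup_{\eta\to0}f_\eta(\sigma)\le\frac{b_k}{a_k}\,(d_k-b_kr)_+ .
$$
\end{lem}

\begin{proof}
As $\eta\to0$ we have $1-\theta(\sigma-jM)\to0$ for $j<k$. By \eqref{eq:negligible}, $p_j\to0$ uniformly on $R\cap\Sigma_\sigma$ for $j>k$. So \eqref{eq:w} gives
\begin{equation}\label{eq:wp}
w\le p_k+o(1)\quad\text{uniformly on }R\cap\Sigma_\sigma .
\end{equation}
If $\sigma\le1$, then \eqref{eq:negligible} applies to $j=k$ as well, and $f_\eta(\sigma)\to0$. We therefore assume $\sigma>1$. Then $\chi(\sigma)=1$, and
\begin{equation}\label{eq:levels}
\eta\log\lambda_j(\sigma)\to0\quad(j<k),\qquad \eta\log\lambda_k(\sigma)\to-r .
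\end{equation}

We may assume that the upper limit in the statement is positive. Choose $\eta_i\to0$ and points $x_i\in K\cap\Sigma_\sigma$, for the parameter $\eta_i$, such that $S(x_i)$ tends to this upper limit. The trajectories $x_i(\tau)=\phi^\tau(x_i)$, $0\le\tau\le\tau_*$, lie in $R$ and are uniformly Lipschitz. After passing to a subsequence, they converge uniformly to a Lipschitz path $x(\tau)$ with $x(0)\in K$, and the functions $p_j(x_i(\tau))$ converge weak-$*$ in $L^\infty$ to functions $\bar p_j\ge0$. By \eqref{eq:V},
\begin{equation}\label{eq:limit}
\dot x=\sum_{j\le k}\bar p_jX_{u_j},\qquad\sum_{j\le k}\bar p_j=1\qquad\text{almost everywhere.}
\end{equation}
By \eqref{eq:Sbound} and \eqref{eq:wp}, it suffices to bound $\int_0^{\tau_*}\bar p_k\,d\tau$.

On $\Sigma_\sigma$ we have $\eta\log p_j=\eta\log\lambda_j(\sigma)-u_j$, and this is nonpositive. Hence \eqref{eq:levels} gives
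\begin{equation}\label{eq:constraints}
u_{k-1}(x(\tau))\ge0,\qquad u_k(x(\tau))\ge-r\qquad\text{for all }\tau .
\end{equation}
The same identity shows that $\bar p_k=0$ almost everywhere on the set where $u_k(x(\tau))>-r$.

We now use the positivity of \emph{all} the brackets in Definition \ref{def:fan} (a). Put $\delta=\min_{j<k}\{u_j,u_k\}>0$. By \eqref{eq:limit},
\begin{equation}\label{eq:monotone}
\frac d{d\tau}u_k(x(\tau))=\sum_{j<k}\bar p_j\{u_j,u_k\}\ge\delta(1-\bar p_k)\ge0 .
\end{equation}
So the set where $u_k(x(\tau))=-r$ is either empty or an initial interval $[0,\tau_1]$. If it is empty, then $\int\bar p_k=0$. Otherwise the left side of \eqref{eq:monotone} vanishes on $[0,\tau_1]$, which forces $\bar p_k=1$ almost everywhere there. Thus $\int\bar p_k=\tau_1$, and $\dot x=X_{u_k}$ on $[0,\tau_1]$.

On this interval $y_{k-1}$ decreases at the constant rate $a_k/b_k$. Since $x(0)\in K$, Definition \ref{def:fan} (b) gives
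$$
y_{k-1}(x(0))\le y_k(x(0))+d_k=d_k-b_kr .
$$
By \eqref{eq:constraints} we have $y_{k-1}(x(\tau_1))\ge0$. Therefore $\tau_1\le b_k(d_k-b_kr)/a_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chart}]
The first sum in \eqref{eq:w} is at most $1-\theta(\sigma-mM)$. So \eqref{eq:Sbound} gives
$$
f_\eta(\sigma)\le(1+C)\tau_*\quad(0\le\sigma\le mM),\qquad
f_\eta(\sigma)\le\tau_*e^{-(\sigma-mM)/\eta}\quad(\sigma>mM).
$$
Thus the $f_\eta$ have a common integrable majorant on $[0,\infty)$, and they tend to zero on $(mM,\infty)$. By Fatou's lemma and Lemma \ref{lem:key},
$$
\limsup_{\eta\to0}\int_0^\infty f_\eta\,d\sigma\le\sum_{k=1}^m\int_0^\infty\frac{b_k}{a_k}(d_k-b_kr)_+\,dr=\sum_{k=1}^m\frac{d_k^2}{2a_k}<a .
$$

Fix $\eta$ with $\int_0^\infty f_\eta<a$, and choose $\sigma_1>\max(0,\max_KG)$. Since $f_\eta$ is upper semicontinuous, there is a smooth function $\bar f>f_\eta$ on $\R$, equal to $1$ outside a compact set, with $\int_0^{\sigma_1}\bar f<a$. Put
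$$
P=\frac S{\bar f(G)},\qquad Q=\int_0^G\bar f(\sigma)\,d\sigma .
$$
The map $(S,G)\mapsto(P,Q)$ is a diffeomorphism of $\R^2$ with $dP\wedge dQ=dS\wedge dG$. By Lemma \ref{lem:flowbox}, $(P,Q,\Xi)$ is a symplectic diffeomorphism from $U$ onto $\R^{2n}$. Property (1) follows from \eqref{eq:Sbound} and the choice of $\bar f$. Property (2) is \eqref{eq:halfspace}.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Theorem \ref{thm:lag}}\label{sec:proofs}

\subsection{The upper bounds}\label{subsec:upper}

Let $K$ be smooth strongly convex, let $c$ be as in Lemma \ref{lem:clarke}, and let $a>c$. Take the fan of Proposition \ref{prop:fan} and the coordinates of Proposition \ref{prop:chart}.

The Hamiltonian flow of $-aP$ lowers $Q$ at speed $a$ and fixes $P$ and $\Xi$. The set swept by $K$ in time one is a compact subset of $\{0<P<1\}\subset U$. Multiply $-aP$ by a cutoff function with values in $[0,1]$ which equals $1$ near this set and has compact support in $\{0<P<1\}$. We obtain a compactly supported Hamiltonian on $\R^{2n}$ with values in $[-a,0]$. Its time-one map $\psi$ satisfies
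\begin{equation}\label{eq:push}
\|\psi\|\le a,\qquad\psi(K)\subset\{Q<0\}\subset\{y_0<0\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In the closed case $y_0\ge0$ on $K$. So $\psi$ displaces $K$, and $e(K)\le a$. Moreover $Q>0$ on $K$ by Proposition \ref{prop:chart} (2). Hence $(P,Q,\Xi)$ embeds $K$ into
$$
(0,1)\times(0,a)\times\R^{2n-2}\cong D^2(a)\times\C^{n-1},
$$
and $c_Z(K)\le a$. Letting $a$ decrease to $\cE(K)$ and using \eqref{eq:classical}, we obtain the theorem.
\end{proof}

In the chord case $y_0$ vanishes on $L$. So \eqref{eq:push} gives $\psi(K)\cap L=\emptyset$, and therefore $e(K,L)\le c(K,L)$.

\subsection{The lower bound in Theorem \ref{thm:lag}}\label{subsec:lower}

This is an energy--capacity inequality of a familiar kind; compare \cite{hls}. We use the following test function, in the chord case here and in the closed case in Section \ref{sec:cylinder}.

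Given $0<\kappa<c$, choose a smooth function $\varphi$ on $[0,\infty)$ which equals $\kappa$ near $0$, vanishes near $[1,\infty)$, and satisfies $-c<\varphi'<0$ in between. Put
\begin{equation}\label{eq:test}
F=\varphi\circ H .
\end{equation}
Let $0\le s\le1$. A nonconstant time-one trajectory of $sF$ is a dilate of a characteristic of $\partial K$, run backwards for a time less than $c$. It is therefore not admissible. So every admissible time-one trajectory of $sF$ is constant, and its action is $0$ or $s\kappa$.

Suppose that the time-one map of a compactly supported Hamiltonian $E$ satisfies $\phi_E^1(L)\cap K=\emptyset$. Since the Hofer norm is invariant under inversion, it suffices to show that $\|E\|\ge\kappa$.

Identify $(\R^{2n},L)$ with $T^*\R^n$ and its zero section. Dividing $\R^n$ by a large lattice, we may regard $E$ and $F$ as Hamiltonians on $T^*T^n$, with $L$ as the zero section. Let $\ell$ be the Lagrangian spectral invariant of the fundamental class, due to Viterbo and Oh. We use the following properties, for which we refer to \cite[Section 2]{mvz}.
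\begin{enumerate}
\item $\ell(E)$ depends continuously on $E$. It belongs to the set of actions of time-one chords from $L$ to $L$, which is nowhere dense.
\item If $E$ is $C^2$-small, then $\ell(E)$ is the largest of these actions.
\item $\ell(E)\le\int_0^1\max E_t\,dt$ and $\ell(E\#E')\le\ell(E)+\ell(E')$, where $E\#E'$ generates $\phi^t_E\phi^t_{E'}$.
\end{enumerate}

By (1) and (2), $\ell(sF)=s\kappa$ for all $s\in[0,1]$. Since $F$ vanishes near $\phi^1_E(L)$, the set of actions of $(sF)\#E$ does not depend on $s$. So $\ell(F\#E)=\ell(E)$ by (1). Let $\overline E$ generate $(\phi_E^t)^{-1}$. Then (3) gives
$$
\kappa=\ell(F)\le\ell(F\#E)+\ell(\overline E)=\ell(E)+\ell(\overline E)\le\|E\| .
$$
Letting $\kappa$ increase to $c(K,L)$ completes the proof of Theorem \ref{thm:lag}.\qed

\section{Comparison with linear maps}\label{sec:linear}

The following example shows that the method of \cite{go} cannot give Theorem \ref{thm:main}, even up to a universal factor.

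\begin{prop}\label{prop:linear}
Let $n\ge8$, and let $K_n\subset\C^n$ be the convex hull of the curve $x(\vartheta)=(e^{i\vartheta},e^{2i\vartheta},\dots,e^{ni\vartheta})$. Then
$$
c_Z(K_n)\le\frac{\pi}{4(\log n-2)},
$$
but no affine symplectic map sends $K_n$ into $D^2(a)\times\C^{n-1}$ with $a<1$.
\end{prop}

\begin{proof}
For a unit vector $v$, the function $\langle v,x(\vartheta)\rangle$ has mean $0$ and variance $1/2$. So its oscillation is at least $\sqrt2$. Thus $K_n$ contains the origin in its interior and has width at least $\sqrt2$ in every direction. Its orthogonal projection to any real $2$-plane therefore has area at least $1$. If $f,g$ are affine functions with $\{f,g\}=1$, then $|\nabla f\wedge\nabla g|\ge1$, and so $(f,g)(K_n)$ has area at least $1$. This proves the second assertion.

For the first, put $\beta_k=2(1-\frac k{n+1})$ and consider the loop with coordinates $z_k(\tau)=-\frac{\beta_k}ke^{2\pi ik\tau}$, $0\le\tau\le1$. The Fej\'er kernel $1+\sum_{k=1}^n\beta_k\cos k\vartheta$ is nonnegative, so
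$$
\langle x(\vartheta),-J\dot z(\tau)\rangle=-2\pi\sum_{k=1}^n\beta_k\cos k(\vartheta-2\pi\tau)\le2\pi .
$$
Hence $\CI(z)=\frac14\int_0^1h_{K_n}(-J\dot z)^2\,d\tau\le\pi^2$. On the other hand,
$$
\CA(z)=\pi\sum_{k=1}^n\frac{\beta_k^2}k\ge4\pi(\log n-2).
$$
For loops on $[0,1]$ we have $\cE\cdot\CA\le\CI$ by the proof of Lemma \ref{lem:clarke}, and this extends to all convex bodies by continuity. Now apply Theorem \ref{thm:main}.
\end{proof}

\section{Displacement inside cylinders}\label{sec:cylinder}

In this section we prove Theorem \ref{thm:cyl}. For a closed spherically monotone or aspherical symplectic manifold $X$, let $\rho_X(F)$ be the spectral invariant of the fundamental class. We choose signs so that $\rho_X$ is nondecreasing in $F$. We need the following facts about autonomous Hamiltonians.
\begin{enumerate}
\item If $F\ge0$ and $\psi$ displaces the support of $F$, then $\rho_X(F)\le\|\psi\|$ \cite{usher}.
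\item $\rho_{X_1\times X_2}(F_1\oplus F_2)=\rho_{X_1}(F_1)+\rho_{X_2}(F_2)$ \cite[Theorem 5.1]{ep}.
\item If $X$ is a product of $2$-spheres of equal area, then the product $N$ of the equators is heavy \cite{ep}. Hence $\rho_X(F)\ge\min_NF$.
\item If $X$ is a standard symplectic torus, then $\rho_X(F)$ depends continuously on $F$ and is the action of a contractible one-periodic orbit. It equals $\max F$ when $F$ is $C^2$-small \cite{schwarz,usher}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:cyl}]
Put $Y=D^2(1)^l\times K$. By Theorem \ref{thm:main}, $K$ is displaced in $\C^k$ by Hamiltonians of norm arbitrarily close to $\cE(K)$. Multiply such a Hamiltonian by a compactly supported function $D^2(1+\e)^l\to[0,1]$ which equals $1$ near the closure of $D^2(1)^l$. The product has the same norm and displaces $Y$. Thus $e^Z(Y)\le\cE(K)$.

For the opposite inequality we may approximate $K$ from inside and assume that it is smooth strongly convex. Suppose that $\psi$ displaces $Y$, and fix a compactly supported Hamiltonian generating it. Regard $D^2(1+\e)$ as the complement of a point in the sphere $S^2(1+\e)$ of area $1+\e$. Then $Y$ and the support of the Hamiltonian embed into $X=X_1\times X_2$, where $X_1=S^2(1+\e)^l$ and $X_2$ is the quotient of $\C^k$ by a large lattice.

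Since $(1+\e)/2<1$, the product $N$ of the equators lies in $D^2(1)^l$. Choose a smooth function $\nu:X_1\to[0,1]$ which is supported in $D^2(1)^l$ and equals $1$ on $N$.

Let $0<\kappa<\cE(K)$, and let $F$ be the function \eqref{eq:test} of the closed case, regarded as a function on $X_2$. Applying (4) to the family $sF$ gives $\rho_{X_2}(F)=\kappa$. The function $\nu F$ on $X$ is nonnegative and supported in $Y$. Since $(1-\nu)(\kappa-F)\ge0$, it satisfies
$$
\nu F\ge\kappa(\nu-1)\oplus F .
$$
By (1), (2) and (3), the norm of the chosen Hamiltonian is therefore at least
$$
\rho_X(\nu F)\ge\rho_{X_1}\bigl(\kappa(\nu-1)\bigr)+\rho_{X_2}(F)\ge\kappa .
$$
Letting $\kappa$ increase to $\cE(K)$ finishes the proof.
\end{proof}

\end{document}
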